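\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nr}{N}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}
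\DeclareMathOperator{\diag}{diag}

\title{Rational points on cubic surfaces with a rational line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth cubic surface over $\Q$ containing a rational line has $O(B^{4/3+\eps})$ rational points of height at most $B$ outside its lines. As a consequence, we establish the Batyrev--Manin conjecture on these surfaces for a new range of ample heights.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X\subset\PP^3$ be a smooth cubic surface over $\Q$, and let $U\subset X$ be the complement of its $27$ lines. For $x\in\PP^3(\Q)$ with coprime integer coordinates $x_0,\dots,x_3$, put $H(x)=\max_i|x_i|$. We study the counting function
\[
N_U(B)=\#\{x\in U(\Q):H(x)\le B\}.
\]
All implied constants may depend on $X$ and $\eps$.

\begin{theorem}\label{thm:main}
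Suppose that $X$ contains a line defined over $\Q$. Then, for every $\eps>0$ and $B\ge1$, we have
\[
N_U(B)\ll B^{4/3+\eps}.
\]
\end{theorem}

For example, this applies to $G(x_0,x_1)=G(x_2,x_3)$ for every integral binary cubic form $G$ of nonzero discriminant.

A rational line $L\subset X$ gives a conic bundle $X\to\PP^1$ with fibre class $F=-K_X-L$. For heights which give enough weight to the base of this bundle, Theorem~\ref{thm:main} leads to the asymptotic formula predicted by Batyrev--Manin \cite{BM}.

\begin{theorem}\label{thm:asymptotic}
Let $X$ be as in Theorem~\ref{thm:main} and let $\alpha>1/2$ be rational. Let $H_\alpha$ be the height given by an adelic metric on the ample $\Q$-divisor $-K_X+\alpha F$. Then there is a constant $c>0$ such that
\[
\#\{x\in U(\Q):H_\alpha(x)\le B\}\sim cB
\]
as $B\to\infty$.
\end{theorem}

The conjecture of Batyrev--Manin predicts that $N_U(B)\ll B^{1+\eps}$. This is not known for any smooth cubic surface, and we do not prove it. The exponent $4/3$ is due to Heath-Brown \cite{HB97} when $X$ contains three coplanar rational lines. His result was extended to number fields by Broberg \cite{Broberg}, and a simpler proof was given by Browning--Swarbrick Jones \cite{BSJ}. These arguments use all three conic bundles: every point lies on a fibre of height $O(B^{2/3})$ in at least one of them. With only one line, fibres of height as large as $B$ have to be considered.

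For arbitrary $X$, Salberger's determinant method gives the exponents $\sqrt3$ and $12/7$; see \cite{Sal23,Sal15}. Heath-Brown \cite{HB98} obtained the exponent $4/3$ for all $X$ under the hypothesis that the rank of an elliptic curve is $o(\log N)$, where $N$ is its conductor. Glas--Hochfilzer \cite{GH} extended this conditional method to other del Pezzo surfaces and global fields. Theorem~\ref{thm:main} removes the hypothesis whenever $X$ has a rational line; it says nothing about surfaces without one. Theorem~\ref{thm:asymptotic} was proved for $\alpha>1$, over any number field, by Frei--Loughran \cite{FL}. Our implied constants are ineffective, since we use an estimate from \cite{BSJ} that depends on Roth's theorem.

\subsection*{Proof strategy}
Let $T$ be the height of the fibre through $x$. Known estimates for conics deal with $T\le B^{2/3}$, so suppose that $T>B^{2/3}$. The main case is that in which the conic bundle is relatively minimal. Its even Clifford algebra $\cO$ is then a graded order over $\Z[u,v]$ in a quaternion division algebra, and $x$ defines a left ideal of $\cO$.

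We choose a short element $\varphi$ of this ideal in a large fixed degree $n$. The reduced norm of $\varphi$ is divisible by the linear form defining the fibre through $x$. The quotient is a binary form $f$ of degree $d\approx2n$, and Minkowski's theorem bounds its coefficients by a number $S$ with
\[
S^{2d}\approx B^2/T\le B^{4/3}.
\]
Modulo $f$, the element $\varphi$ becomes a $2\times2$ matrix of rank one. We show that $x$ can essentially be recovered from $f$ and the image of this matrix.

There are about $S^d$ choices for $f$. For each of them, the possible images fall into about $S^d$ classes, which play the role of ideal classes together with their archimedean shapes. By duality, the number of images in one class is governed by the first minimum of the ideal of $x$ in degree $n+1$. A pigeonhole argument provides a degree $n$ at which this minimum barely drops, and then each class contains few images. The argument loses bounded powers of $S$ at several points. These losses are harmless because $S=B^{O(1/n)}$.

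We cannot arrange that $f$ is irreducible, or even squarefree. For this reason we replace class number bounds by a volume computation which does not involve the discriminant of $f$. This is carried out in Section~\ref{sec:lines} and applied in Section~\ref{sec:minimal}. Conic bundles that are not relatively minimal are easier, and are treated by a separate lattice argument in Section~\ref{sec:split}.

Several ingredients have well-known precedents. For modules over the even Clifford algebra of a quadric fibration, see Kuznetsov \cite{Kuz}. Describing a vector bundle on a surface through the cokernel of a tuple of sections is a standard device in geometry, as in Lazarsfeld \cite{Laz}. The volume computation is a form of the unfolding behind the class number formula, and sums over ideals of nonmaximal orders are used in a similar way by Yun \cite{Yun}.

\section{Preliminaries}

We write $|f|$ for the Euclidean norm of the coefficient vector of a binary form $f$, or of a tuple of forms. We will often use Gelfond's inequality $|fg|\asymp|f||g|$ for forms of bounded degree.

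\subsection{Geometry of numbers}
We denote the successive minima of a Euclidean lattice $\Lambda$ of rank $r$ by $\lambda_1(\Lambda)\le\dots\le\lambda_r(\Lambda)$. Their product is $\asymp_r\det\Lambda$, and the minima of the dual lattice $\Lambda^*$ are comparable to their inverses; see \cite[Chapter VIII]{Cassels}.

\begin{lemma}\label{lem:dual}
Let $\Lambda'\subseteq\Lambda$ have finite index. The number of linear functionals on $\Lambda\otimes\R$ of norm at most $\rho$ which take integer values on $\Lambda'$ is
\[
\ll_r[\Lambda:\Lambda']\prod_{i=1}^r\bigl(1+\rho\lambda_i(\Lambda)\bigr).
\]
\end{lemma}

\begin{proof}
The functionals lie in $[\Lambda:\Lambda']$ cosets of $\Lambda^*$. Taking differences, each coset contributes at most the number of points of $\Lambda^*$ of norm at most $2\rho$. This number is $\ll_r\prod_i(1+\rho/\lambda_i(\Lambda^*))$.
\end{proof}

\subsection{The conic bundle}
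We may assume that $X$ is given by an integral cubic form $\Phi$ and that $L$ is the line $x_2=x_3=0$. Set
\[
q(u,v;\xi)=\xi_2^{-1}\Phi(\xi_0,\xi_1,u\xi_2,v\xi_2).
\]
This is a ternary quadratic form in $\xi$ over $\Z[u,v]$. The coefficient of $\xi_i\xi_j$ is a form of degree $a_i+a_j$, where $(a_0,a_1,a_2)=(\frac12,\frac12,\frac32)$. Since $X$ is smooth, the discriminant $\Delta(u,v)$ of $q$ is a squarefree quintic form.

Every $x\in U(\Q)$ has coprime coordinates $(\xi_0,\xi_1,t_0\xi_2,t_1\xi_2)$, where $t=(t_0,t_1)$ and $\xi$ are primitive integer vectors satisfying
\[
q(t;\xi)=0,\qquad \xi_2\ne0,\qquad \Delta(t)\ne0.
\]
We put $T(x)=\max(|t_0|,|t_1|)$. This is a height associated with $F$.

\begin{lemma}\label{lem:conics}
For $T\ge1$, the number of $x\in U(\Q)$ with $H(x)\le B$ and $T\le T(x)<2T$ is $\ll T^\eps(T^2+B)$.
\end{lemma}

\begin{proof}
We may assume $T\le B$. By \cite[Theorem 2.2]{BSJ}, the number of such pairs $(t,\xi)$ with $|\xi_i|\le B_i$, where $B_i\ge1$, is
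\[
\ll T^{2+\eps}\bigl(1+(B_0B_1B_2/T^5)^{1/3}\bigr).
\]
Take $(B_0,B_1,B_2)=(B,B,B/T)$.
\end{proof}

Call an irreducible factor of $\Delta$ over $\Q$ \emph{split} if the two lines in the fibre above one of its roots are both defined over the field of that root. The conic bundle is \emph{relatively minimal} if no factor is split.

\subsection{The even Clifford algebra}
The Clifford algebra of $q$ is generated over $\Z[u,v]$ by $e_0,e_1,e_2$, subject to $y^2=q(y)$ for $y=\sum y_ie_i$. It is graded by $\deg e_i=a_i$. Its even part $\cO$ has the basis
\[
(\epsilon_0,\epsilon_1,\epsilon_2,\epsilon_3)=(1,e_0e_1,e_0e_2,e_1e_2),
\]
with degrees $(b_0,b_1,b_2,b_3)=(0,1,2,2)$. For $n\ge1$, the part $\cO_n$ of degree $n$ is a lattice of rank $4n-1$. Reversing products gives the standard involution, and we write $\Nr(\varphi)=\varphi\bar\varphi$ and $\Tr(\varphi)=\varphi+\bar\varphi$.

\begin{lemma}\label{lem:clifford}
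The following statements hold.
\begin{enumerate}
\item The determinant of $(\Tr(\epsilon_i\bar\epsilon_j))_{i,j}$ is a nonzero constant multiple of $\Delta^2$.
\item Suppose that $\Delta(t)\ne0$, $\xi\ne0$ and $q(t;\xi)=0$. In the Clifford algebra of $q(t;\cdot)$ over $\Q$, an even element $\varphi$ satisfies $\varphi\xi=0$ if and only if $\varphi=y\xi$ with $y\in\Q^3$. These elements form a space of dimension $2$.
\end{enumerate}
If the conic bundle is relatively minimal, then also:
\begin{enumerate}
\setcounter{enumi}{2}
\item The form $\Nr$ is anisotropic over $\Q(u,v)$.
\item Let $g\mid\Delta$ have degree $\gamma\ge0$. If $\omega\in\cO_n\otimes\Q$ and $g^2\mid\Nr(\omega)$, then $g\mid\omega$. Moreover, $\{\omega\in\cO_{\gamma+1}\otimes\Q:g\mid\Nr(\omega)\}$ is a vector space of dimension $2\gamma+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a diagonal form $\langle a,b,c\rangle$, the norm form is $\langle1,ab,ac,bc\rangle$. A change of basis of determinant $\delta$ multiplies $\Delta$ by $\delta^2$ and the determinant in (1) by $\delta^4$. This proves (1).

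In (2), the elements $y\xi$ form a plane, and they annihilate $\xi$ because $\xi^2=0$. The annihilator is a proper left ideal of a quaternion algebra, so it cannot be larger.

For (3) and (4), dehomogenise and localise at an irreducible factor $\varpi$ of $\Delta$. Over this discrete valuation ring we have $q\simeq\langle a,b,c\varpi\rangle$ with units $a,b,c$. Hence
\[
\Nr\simeq\langle1,ab\rangle\perp c\varpi\langle a,b\rangle.
\]
The factor is not split, so $-ab$ is not a square modulo $\varpi$. Thus $\varpi\mid\Nr(\omega)$ exactly when $\varpi$ divides the first two coordinates of $\omega$, and $\varpi^2\mid\Nr(\omega)$ exactly when it divides all four. This gives (3) and the first part of (4). Finally, forms of any degree at least $\gamma-1$ take arbitrary values on the scheme $g=0$. So $g\mid\Nr(\omega)$ imposes $2\gamma$ independent linear conditions on $\cO_{\gamma+1}\otimes\Q$, which has dimension $4\gamma+3$.
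\end{proof}

\subsection{Rings attached to binary forms}\label{sec:rings}
Let $f\in\Z[u,v]$ be a primitive form of degree $d\ge1$ with $f_0=f(1,0)\ne0$. We allow repeated factors. Put
\[
A=\Q[\theta]=\Q[u]/(f(u,1)),
\]
and let $R\subset A$ be the ring of functions on the subscheme $f=0$ of $\PP^1_\Z$. We use the following facts from Wood \cite[\S2 and Appendix A]{Wood}; they are immediate when $d=1$. The ring $R$ is an order, the fractional ideal $R_1=R+R\theta$ is invertible, and its powers $R_j=R_1^j$, for $j\in\Z$, satisfy
\begin{equation}\label{eq:wood}
[R_{j+1}:R_j]=|f_0|,\qquad R_{d-1}=\Z+\Z\theta+\dots+\Z\theta^{d-1}.
\end{equation}
In particular, the value at $(\theta,1)$ of an integral form of degree $j$ lies in $R_j$.

Let $\lc:A\to\Q$ be the coefficient of $\theta^{d-1}$ in the basis $1,\dots,\theta^{d-1}$. If $\alpha\in R_{d-2}$, then both $\alpha$ and $\theta\alpha$ lie in $R_{d-1}$. As $f$ is primitive, it follows that
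\begin{equation}\label{eq:lc}
\lc(R_{d-2})\subseteq f_0\Z.
\end{equation}

For a prime $p$, write $R_{(p)}=R\otimes\Z_p$. By Hensel's lemma, this is a product of at most two rings of the form $\Z_p[u]/(h)$ with $h$ monic, one for each standard chart of $\PP^1$. Adding their top coefficient functionals gives a functional $\lc_p$ such that $R_{(p)}$ is self-dual under the pairing $\lc_p(\alpha\beta)$.

\section{Counting lines modulo a binary form}\label{sec:lines}

Let $B\ge2$, and let $f$ be as in Section~\ref{sec:rings}. We assume that $f$ is coprime to $\Delta$ and that
\begin{equation}\label{eq:monic}
|f|\ll|f_0|\le B.
\end{equation}
In this section, implied constants may depend on $d$ and on the constant in \eqref{eq:monic}.

Specialising $\cO$ at $(\theta,1)$ gives an Azumaya algebra $D$ over $A$, which contains the order
\[
\fD=\bigoplus_{i=0}^3R_{-b_i}\epsilon_i.
\]
For a place $w$ of $\Q$, put $A_w=A\otimes\Q_w$ and $D_w=D\otimes\Q_w$. On $A_\infty$ and $D_\infty$, let $|\cdot|$ be the maximum norm in the bases $(\theta^j)$ and $(\theta^j\epsilon_i)$. By \eqref{eq:monic}, the structure constants of these algebras are bounded.

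Call $\varphi\in\cO_m$ \emph{admissible} if $m\le d+3$, $|\varphi|\le B$, $f\mid\Nr(\varphi)$, and no irreducible factor of $f$ divides $\varphi$. Suppose that such an element exists. It is a nonzero zero divisor over every residue field of $A$. Lifting idempotents, we may therefore fix an isomorphism $D\simeq M_2(A)$, under which $\Nr$ is the determinant.

Put $E=A^2$, and call a vector in $E$ \emph{unimodular} if its entries generate $A$. The image in $D$ of an admissible $\varphi$ is $\va\vb^t$ with $\va,\vb\in E$ unimodular. We call $A\va$ the \emph{line of $\varphi$}, and we define
\[
\nu(\varphi)=\#\{\va'\in\fD\va:\va'=\beta\va\text{ for some }\beta\in D_\infty\text{ with }|\beta|\le2\}.
\]
This number depends only on the line. The aim of this section is the following bound.

\begin{proposition}\label{prop:lines}
The admissible $\varphi$ with $\nu(\varphi)\le\nu_0$ have
\[
\ll\nu_0|f|^{d+19}(\log B)^{O(1)}
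\]
distinct lines.
\end{proposition}

Set $R_{(\infty)}=\{\alpha\in A_\infty:|\alpha|<\frac12\}$ and $\lc_\infty=\lc$. We normalise Haar measure on $A_w$ by $\vol R_{(w)}=1$, and we give $E_w=A_w^2$ the product measure. For $\alpha\in A_w$, let $|\alpha|_w$ be the absolute value of its norm to $\Q_w$.

\subsection{A local integral}
For $z\in A_w$, define
\[
\eta_w(z)=\vol\{\alpha\in R_{(w)}:z\alpha\in R_{(w)}\}.
\]

\begin{lemma}\label{lem:eta}
We have $\int_{A_p}\eta_p(z)^2\,dz\le1+O(1/p)$ and $\int_{A_\infty}\eta_\infty(z)^2\,dz\ll1$.
\end{lemma}

\begin{proof}
We begin with a prime $p$. If $z\in A_p/R_{(p)}$ has annihilator $I$, then $\eta_p(z)=[R_{(p)}:I]^{-1}$. By self-duality, exactly $[R_{(p)}:I]$ classes are killed by $I$. Hence the integral is at most $\sum_I[R_{(p)}:I]^{-1}$, where $I$ runs over ideals of finite index. It suffices to bound this sum for a ring $\Z_p[u]/(h)$, with $h$ monic of degree $n\le d$.

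Consider an ideal $I\subseteq\Z_p[u]$ of finite index containing some monic polynomial of degree $n$. Choose $g_i\in I$ of degree $i$ with leading coefficient $p^{k_i}$, where $k_i$ is least possible. Then $k_0\ge\dots\ge k_n=0$, the $g_i$ generate $I$, and the index of $I$ is $p^{k_0+\dots+k_{n-1}}$. Let $I_{<i}$ be the $\Z_p$-span of $g_0,\dots,g_{i-1}$. Since
\[
p^{k_{i-1}-k_i}g_i\in ug_{i-1}+I_{<i},
\]
there are at most $p^{i(k_{i-1}-k_i)}$ choices for $g_i$ modulo $I_{<i}$. So there are at most $p^{k_0+\dots+k_{n-1}}$ ideals of a given type $(k_i)$.

The substitutions $u\mapsto u+c$, for $c\in\Z_p$, permute the ideals of each type. The proportion of them that contain $h$ is therefore the average over $I$ of the measure of $\{c:h(u+c)\in I\}$. In $\Z_p[u]/I$ the element $1$ has maximal additive order $p^{k_0}$, so there is an additive homomorphism to $\Z/p^{k_0}\Z$ taking $1$ to $1$. Applying it to $h(u+c)$, we see that $c$ satisfies a monic congruence of degree $n$ modulo $p^{k_0}$. Every solution is within $p^{-k_0/n}$ of a root of a monic lift, so the solutions have measure at most $np^{-\lceil k_0/n\rceil}$. Our sum is thus at most
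\[
1+\sum_{k_0\ge1}(k_0+1)^{n-1}np^{-\lceil k_0/n\rceil}=1+O(1/p).
\]

We turn to the real place. If $\tau_i$ are the singular values of multiplication by $z$, then $\eta_\infty(z)^{-1}\asymp\prod_i(1+\tau_i)$. In particular, $|z|\ll\eta_\infty(z)^{-1}\ll(1+|z|)^d$. It suffices to show that, for large $Z$, the set
\[
\mathcal E=\{z:Z\le\eta_\infty(z)^{-1}<2Z\}
\]
has volume $O(Z^{2-\kappa})$ for some $\kappa=\kappa(d)>0$. Note that $|z|\gg Z^{1/d}$ on $\mathcal E$.

For $c\in[0,1]$, put $s_j=\lc(z(\theta+c)^j)$. The Hankel matrix $(s_{i+j})_{0\le i,j\le d}$ is obtained from the matrix of multiplication by $z$ by multiplying on both sides by bounded matrices. So all its minors are $O(Z)$ when $z\in\mathcal E$. Among them are
\[
G_{2k}=\det(s_{i+j})_{0\le i,j\le k},\qquad G_{2k+1}=\det(s_{i+j+1})_{0\le i,j\le k}.
\]
With $G_{-1}=G_{-2}=1$, the difference $G_j-s_jG_{j-2}$ depends only on $s_0,\dots,s_{j-1}$. We claim that, for $n\le d$,
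\begin{equation}\label{eq:hankel}
\vol\{(s_0,\dots,s_n)\in\R^{n+1}:s_j,G_j=O(Z)\text{ for }j\le n\}\ll Z^2(\log Z)^{n+1}.
\end{equation}
Indeed, each $G_j$ is a fixed nonzero polynomial, so the part where some $|G_j|<Z^{-C}$ has volume $O(1)$ if $C$ is large. The remainder splits into $O((\log Z)^{n+1})$ pieces on which $|G_j|\asymp\gamma_j$. Integrating over $s_n,\dots,s_0$ in this order bounds the volume of each piece by $O(\prod_j\gamma_j/\gamma_{j-2})=O(\gamma_n\gamma_{n-1})$, where $\gamma_{-1}=\gamma_{-2}=1$. This proves \eqref{eq:hankel}.

Now write $h(u)=f(u,1)/f_0$ and $h(u-c)=\sum_jh_j(c)u^j$. Then $\sum_jh_j(c)s_j=0$. Put
\[
J=\lc(zh'(\theta))=\sum_{j=1}^djh_j(c)s_{j-1}.
\]
For fixed $c$, the map $z\mapsto(s_0,\dots,s_{d-1})$ preserves volume. Since $\partial s_j/\partial c=js_{j-1}$, the map $(z,c)\mapsto(s_0,\dots,s_d)$ has Jacobian $\pm J$. Where $J\ne0$ it is at most $d$-to-one, because $c$ is then a simple root of $\sum_jh_j(c)s_j$. By \eqref{eq:hankel} with $n=d$, the part of $\mathcal E$ where $|J|\ge Z^{1/(2d)}$ has volume $\ll Z^{2-1/(2d)}(\log Z)^{d+1}$.

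For the other part of $\mathcal E$, we take its product with $[0,1]$ and use the coordinates $(s_0,\dots,s_{d-1},c)$. For fixed $s_j$, the quantity $J$ is a polynomial in $c$ of degree less than $d$. Its coefficients are related to the $s_j$ by a bounded triangular matrix with bounded inverse, so one of them is $\gg Z^{1/d}$. Hence $|J|<Z^{1/(2d)}$ holds only on a set of $c$ of measure $O(Z^{-1/(2d^2)})$. Applying \eqref{eq:hankel} with $n=d-1$ finishes the proof.
\end{proof}

\subsection{Local densities}
Put $\fB_p=\fD\otimes\Z_p$ and $\fB_\infty=\{\psi\in D_\infty:|\psi|<\frac12\}$. Let $\rho_p$ generate $R_1\otimes\Z_p$, and let $\rho_\infty=1$. The basis $(\rho_w^{-b_i}\epsilon_i)$ identifies $\fB_w$ with $R_{(w)}^4$. Let $\Gamma_w$ be the matrix of $\Tr(\psi\bar\psi')$ in this basis, and let $\delta_w=\det\Gamma_w$. The entries of $\Gamma_p$ lie in $R_{(p)}$, and those of $\Gamma_\infty$ are bounded. By Lemma~\ref{lem:clifford}(1), the element $\rho_w^{10}\delta_w$ lies in $A^\times$ and does not depend on $w$. Thus the product formula and \eqref{eq:wood} give
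\begin{equation}\label{eq:delta}
|\delta_p|_p\le1,\qquad\prod_w|\delta_w|_w=|f_0|^{-10}.
\end{equation}
For unimodular $\vy\in E_w$, set $V_w(\vy)=\vol(\fB_w\vy)$. Writing $\vy_z=(1,z)^t$, we define
\[
\sigma_w=\int_{A_w}\frac{dz}{V_w(\vy_z)}.
\]

\begin{lemma}\label{lem:sigma}
We have $\sigma_p\le|\delta_p|_p^{-2}(1+O(1/p))$ and $\sigma_\infty\ll|\delta_\infty|_\infty^{-2}$.
\end{lemma}

\begin{proof}
In this proof, $\preceq$ means $\le$ at a prime and $\ll$ at infinity. First give $D_w$ the measure for which $\vol\fB_w=1$. Let $\chi_w$ be the standard additive character of $\Q_w$. Let $\phi_p$ be the indicator function of $\fB_p$, and let $\phi_\infty$ be the standard Gaussian in our coordinates. Consider
\[
\mathcal G(z)=\int_{D_w}\phi_w(\psi)\,\chi_w\bigl(\lc_w(z\Nr(\psi))\bigr)\,d\psi.
\]
We have
\[
|\mathcal G(z)|^2\preceq\vol\{\psi\in\fB_w:z\Gamma_w\psi\in R_{(w)}^4\}\preceq|\delta_w|_w^{-1}\eta_w(z)^4.
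\]
At a prime, the first inequality follows by expanding the square and using orthogonality. At infinity, its two sides are both comparable to $\prod_i(1+\tau_i)^{-1}$, where the $\tau_i$ are the singular values of $z\Gamma_\infty$. The second inequality follows on taking $\Gamma_w\psi$ as a new variable. By Fourier inversion, the push-forward of $\phi_w(\psi)\,d\psi$ under $\Nr$ has density $\preceq|\delta_w|_w^{-1/2}\int\eta_w^2$.

Now use instead the product measure on the four matrix entries. The Gram determinant of the matrix units is $\pm1$, so $\fB_w$ has volume $|\delta_w|_w^{1/2}$ for this measure. Hence, for measurable $\mathcal N\subseteq A_w$,
\[
\vol\{\psi\in\fB_w:\det\psi\in\mathcal N\}\preceq\vol(\mathcal N)\int\eta_w^2.
\]
Almost every matrix can be written uniquely as
\[
\psi=\begin{pmatrix}\alpha&\beta\\ z\alpha&z\beta+\zeta/\alpha\end{pmatrix},
\]
and then $\det\psi=\zeta$ and $d\psi=d\alpha\,d\beta\,dz\,d\zeta$. Let $\mathcal N$ shrink to $0$. As $\fB_w$ is open, Fatou's lemma yields
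\begin{equation}\label{eq:leray}
\int_{A_w}\vol\{\vb\in E_w:\vy_z\vb^t\in\fB_w\}\,dz\preceq\int\eta_w^2.
\end{equation}

It remains to bound the integrand from below. Pair $E_w$ with itself by $\lc_w(\vb^t\vy)$. At a prime, the dual lattice of $\fB_p\vy_z$ has volume $1/V_p(\vy_z)$. For $\vb$ in this lattice we have $\Tr(\vy_z\vb^t\fB_p)\subseteq R_{(p)}$, so $\delta_p\vy_z\vb^t\in\fB_p$ by Cramer's rule. At infinity, the polar body of $\fB_\infty\vy_z$ has volume $\gg1/V_\infty(\vy_z)$ by Mahler's inequality, and the same reasoning shows that $\delta_\infty\vy_z\vb^t$ is bounded on it. In both cases
\[
|\delta_w|_w^2/V_w(\vy_z)\preceq\vol\{\vb:\vy_z\vb^t\in\fB_w\}.
\]
The lemma follows from \eqref{eq:leray} and Lemma~\ref{lem:eta}.
\end{proof}

\subsection{The global count}

\begin{proof}[Proof of Proposition~\ref{prop:lines}]
Let $\mathcal P$ be the set of lines in question, and fix one admissible element $\varphi_0=\va_0\vb_0^t$. For a large constant $C_1$, put
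\[
\fE=\{\vy\in E:\vy\vb_0^t\in\fD\},\qquad\fE_p=\fE\otimes\Z_p,\qquad\fE_\infty=\{\vy\in E_\infty:|\vy\vb_0^t|\le B^{C_1}\}.
\]
For unimodular $\vy\in E_w$, define
\[
Q_w(\vy)=\vol\{\alpha\in A_w:\alpha\vy\in\fE_w\}.
\]
If $\alpha\in A_w^\times$, then
\begin{equation}\label{eq:scaling}
Q_w(\alpha\vy)=|\alpha|_w^{-1}Q_w(\vy),\qquad V_w(\alpha\vy)=|\alpha|_w^2V_w(\vy).
\end{equation}
So, for unimodular $\va\in E$, the product $Q(\va)=\prod_wQ_w(\va)$ depends only on $A\va$.

Let $\mathcal A$ be the set of unimodular vectors in $\fE\cap\fE_\infty$ that generate a line in $\mathcal P$. We claim that each line $A\va\in\mathcal P$ contains $\gg Q(\va)/|f_0|^{d-1}$ elements of $\mathcal A$.

To see this, let $\varphi=\va\vb^t$ be admissible. The four elements $\vb^t\epsilon_i\va_0$ generate the unit ideal of $A$. Hence $\vb^t\beta\va_0$ is a unit for some $\beta=\sum c_i\epsilon_i$ with integers $0\le c_i\le d$. After rescaling $\va$, we may thus suppose that $\va\vb_0^t=\varphi\beta\varphi_0$. The lattice $\{\alpha\in A:\alpha\va\in\fE\}$ then contains $f_0^{C}R_{d-1}$ for some $C=O(1)$. By \eqref{eq:wood}, its covolume is $|f_0|^{d-1}/\prod_pQ_p(\va)$. The symmetric convex body $\{\alpha\in A_\infty:\alpha\va\in\fE_\infty\}$ has volume $Q_\infty(\va)$ and contains a ball of radius $\gg B^{C_1-2}$. If $C_1$ is large, this radius far exceeds the last minimum of the lattice. The body then contains $\gg Q(\va)/|f_0|^{d-1}$ lattice points, and any proper subspace contains at most a proportion $1/(2d)$ of them. The nonunits of $A$ lie in at most $d$ proper subspaces, which proves the claim.

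For $\va\in\mathcal A$, the lattice $\fD\va\vb_0^t$ is generated by vectors whose coordinates in a reduced basis of $\fD$ are integers of size $B^{O(1)}$. Its saturation in $\fD$ is $\fE\vb_0^t$. Hence $[\fE:\fD\va]\le B^{C_2}$ for some constant $C_2$. Let $\Sigma$ consist of $\infty$ and the primes up to $B^{C_2}$. Then
\begin{equation}\label{eq:outside}
\fB_p\va=\fE_p\qquad(\va\in\mathcal A,\ p\notin\Sigma).
\end{equation}
Since $Q_p(\va)\ge1$ for all $\va\in\mathcal A$ and all $p$, the claim gives
\begin{equation}\label{eq:unfold}
\#\mathcal P\ll|f_0|^{d-1}\sum_{\va\in\mathcal A}\ \prod_{w\in\Sigma}\frac1{Q_w(\va)}.
\end{equation}

We next compare this sum with an integral. Put $\cK_p=\fB_p^\times$ and $\cK_\infty=1+c\fB_\infty$, where $c>0$ is a small constant. The units have density at least $(1-1/p)^{4d}$ in $\fB_p$, as one sees from its semisimple quotient. The functions $V_p$ and $Q_p$ are constant on $\cK_p\va$, while $V_\infty$ and $Q_\infty$ vary by bounded factors on $\cK_\infty\va$. It follows that
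\[
\int_{\cK_p\va}\frac{d\vy}{V_p(\vy)Q_p(\vy)}\ge\frac{(1-1/p)^{4d}}{Q_p(\va)},\qquad
\int_{\cK_\infty\va}\frac{d\vy}{V_\infty(\vy)Q_\infty(\vy)}\gg\frac1{Q_\infty(\va)}.
\]
We also have $\cK_p\va\subseteq\fE_p$ and $\cK_\infty\va\subseteq2\fE_\infty$.

Suppose that the sets $\prod_{w\in\Sigma}\cK_w\va$ and $\prod_{w\in\Sigma}\cK_w\va'$ meet, where $\va,\va'\in\mathcal A$. Then $\va'\in\fB_p\va$ for $p\in\Sigma$, and by \eqref{eq:outside} the same holds for all other primes. Thus $\va'\in\fD\va$. Moreover, $\va'=\beta\va$ with $|\beta|\le2$ at infinity. Hence no point lies in more than $\nu_0$ of these sets.

Finally, substitute $\vy=\alpha\vy_z$, so that $d\vy=|\alpha|_w\,d\alpha\,dz$. By \eqref{eq:scaling},
\[
\int_{\fE_w}\frac{d\vy}{V_w(\vy)Q_w(\vy)}=\int_{A_w}\frac{\vol\{\alpha:\alpha\vy_z\in\fE_w\}}{V_w(\vy_z)Q_w(\vy_z)}\,dz=\sigma_w.
\]
Doubling $\fE_\infty$ only costs a factor $2^d$. Therefore \eqref{eq:unfold} yields
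\[
\#\mathcal P\ll\nu_0|f_0|^{d-1}\sigma_\infty\prod_{p\le B^{C_2}}(1-1/p)^{-4d}\sigma_p.
\]
By Lemma~\ref{lem:sigma}, \eqref{eq:delta} and Mertens' theorem, this is $\ll\nu_0|f_0|^{d+19}(\log B)^{O(1)}$.
\end{proof}

\section{The upper bound for relatively minimal conic bundles}\label{sec:minimal}

In this section we prove Theorem~\ref{thm:main} when no factor of $\Delta$ is split. Fix an integer $M\ge8$, on which implied constants may depend. Assume that $B$ is large, and put
\[
W=B^{4/3},\qquad Y=W^{1/M}\le B^{1/6}.
\]
By Lemma~\ref{lem:conics}, it is enough to bound the size of
\[
\mathcal X=\{x\in U(\Q):H(x)\le B,\ T(x)>B^{2/3}\}.
\]

\subsection{Associating lattices to rational points}
Let $x\in\mathcal X$ have coordinates $(t,\xi)$, and write $T=T(x)$ and $\ell=t_1u-t_0v$. Define
\[
I_n=I_n(x)=\{\varphi\in\cO_n:\varphi(t)\xi=0\}.
\]
These are the graded pieces of a left ideal. If $\varphi\in I_m$ and $\varphi'\in I_n$, then Lemma~\ref{lem:clifford}(2) shows that $(\varphi\bar\varphi')(t)$ has the form $y\xi\xi y'=0$. By Gauss's lemma and Gelfond's inequality, we obtain
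\begin{equation}\label{eq:pairing}
\varphi\bar\varphi'/\ell\in\cO_{m+n-1},\qquad|\varphi\bar\varphi'/\ell|\ll|\varphi||\varphi'|/T.
\end{equation}

\begin{lemma}\label{lem:det}
We have $I_1\otimes\Q=\Q\ell$. For $2\le n\le2M$, the lattice $I_n$ has rank $4n-3$, and
\[
\det I_n\ll BT^{2n-2}\le W^{1/2}T^{(4n-3)/2}.
\]
\end{lemma}

\begin{proof}
An element of $\cO_1$ is $\alpha+\beta e_0e_1$, where $\alpha$ is a linear form and $\beta\in\Z$. The coefficient of $e_0e_1e_2$ in $(\alpha(t)+\beta e_0e_1)\xi$ is $\beta\xi_2$. As $\xi_2\ne0$, an element of $I_1$ has $\beta=0$, and hence $\alpha(t)=0$.

For $n\ge2$, evaluation at $t$ maps $\cO_n$ onto $\bigoplus_i\Z\epsilon_i$. Its kernel $\ell\cO_{n-1}$ has rank $4n-5$ and determinant $O(T^{4n-5})$. The image of $I_n$ has rank $2$ and contains $\Z^3\xi$.

In the real Clifford algebra at $t$, the generators $T^{-a_i}e_i$ have bounded structure constants. Let $\|\cdot\|$ be the Euclidean norm in the basis formed by their ordered products. In this norm, $\Z^3$ has determinant $T^{5/2}$, and $\|\xi\|\ll T^{1/2}B$. The lattice $\Z^3/\Z\xi$ has determinant $T^{5/2}/\|\xi\|$, and $y\mapsto y\xi$ induces a map on it of norm $O(\|\xi\|)$. Therefore $\Z^3\xi$ has determinant $\ll T^{5/2}\|\xi\|\ll T^3B$.

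Every real even element $\psi$ is the value at $t$ of some $\varphi\in\cO_n\otimes\R$ with $|\varphi|\ll T^{-n}\|\psi\|$. Consequently
\[
\det I_n\ll T^{4n-5}\cdot T^{-2n}\cdot T^3B=BT^{2n-2}.
\]
The last inequality in the lemma follows from $T>B^{2/3}$.
\end{proof}

\begin{lemma}\label{lem:short}
There are $1\le m<2M$ and a nonzero $\varphi\in I_m$, divisible by no nonconstant binary form, such that $\mu=|\varphi|^2/T$ satisfies
\[
\mu\ll Y,\qquad\mu^{4m+1}\ll WY^4,\qquad\lambda_1(I_{m+1})\gg|\varphi|Y^{-1/(2M)}.
\]
\end{lemma}

\begin{proof}
For $M\le n\le2M$, put $\mu_n=\lambda_1(I_n)^2/T$. If $\varphi\in I_n$ is nonzero, then $\Nr(\varphi)/\ell$ is a nonzero integral form, by Lemma~\ref{lem:clifford}(3). So \eqref{eq:pairing} gives $\mu_n\gg1$. On the other hand, Lemma~\ref{lem:det} and Minkowski's theorem give $\mu_n^{4n-3}\ll W$, and in particular $\mu_n\ll Y$. Since $\mu_M/\mu_{2M}\ll Y$, there is an $n\in[M,2M)$ with
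\[
\mu_n/\mu_{n+1}\ll Y^{1/M}.
\]

Take a shortest nonzero vector of $I_n$. Its norm is $O((TY)^{1/2})=o(T)$, so it is not divisible by $\ell$. Dividing by the greatest common divisor of its four coordinates therefore gives an element $\varphi\in I_m$, with $1\le m\le n$ and $|\varphi|\ll\lambda_1(I_n)$. Thus $\mu\ll\mu_n\ll Y$ and $\mu^{4m+1}\ll\mu_n^{4n+1}\ll WY^4$. Finally, multiplication by $u^{n-m}$ embeds $I_{m+1}$ isometrically in $I_{n+1}$. Hence
\[
\lambda_1(I_{m+1})\ge\lambda_1(I_{n+1})\gg|\varphi|Y^{-1/(2M)}.\qedhere
\]
\end{proof}

We choose one such $\varphi$ for each $x\in\mathcal X$. By Lemma~\ref{lem:clifford}(4), each irreducible factor of $\Delta$ divides $\Nr(\varphi)$ at most once. We may therefore write
\begin{equation}\label{eq:factor}
\Nr(\varphi)=c\,\ell gf,
\end{equation}
where $c$ is a nonzero integer, $g$ and $f$ are primitive forms, $g\mid\Delta$, and $f$ is coprime to $\Delta$. Put $\gamma=\deg g$ and $d=\deg f$. Then
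\begin{equation}\label{eq:fsize}
d+\gamma=2m-1,\qquad|f|\ll\mu\ll Y.
\end{equation}
Note that $\ell\nmid g$ because $\Delta(t)\ne0$, and $\ell\nmid f$ because $|f|=o(T)$.

Suppose that $d\ge1$. There is an integer $0\le r\le d$ with $|f(1,r)|\gg|f|$. After the substitution $(u,v)\mapsto(u,ru+v)$, we may thus assume \eqref{eq:monic}. This substitution depends only on $f$ and changes all norms by bounded factors. Only $O(1)$ substitutions occur, so the constants in Section~\ref{sec:lines} remain uniform. The element $\varphi$ is admissible for $f$.

\begin{lemma}\label{lem:recover}
The point $x$ is determined by $g$, $f$ and the line of $\varphi$. If $d=0$, it is determined by $g$.
\end{lemma}

\begin{proof}
Suppose that $(x,\varphi)$ and $(x',\varphi')$ give the same data. Then $\varphi$ and $\varphi'$ have the same degree $m$. Modulo $f$, the adjugate $\bar\varphi'$ kills their common line, so $f\mid\bar\varphi'\varphi$. Also $g^2\mid\Nr(\bar\varphi'\varphi)$, so $g\mid\bar\varphi'\varphi$ by Lemma~\ref{lem:clifford}(4). Thus
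\[
\bar\varphi'\varphi=gf\omega\quad\text{with }\omega\in\cO_1\otimes\Q.
\]
The left side belongs to the ideal of $x$, and $g(t)f(t)\ne0$. Hence $\omega\in I_1(x)\otimes\Q=\Q\ell$. By \eqref{eq:factor}, the element $\bar\varphi'\varphi$ is a rational multiple of $\bar\varphi\varphi$, and so $\varphi'$ is a rational multiple of $\varphi$.

Comparing norms shows that $t'=\pm t$. Furthermore, $\varphi(t)\ne0$ and $\varphi(t)\xi=\varphi(t)\xi'=0$. If $\xi$ and $\xi'$ were independent, then $\xi\xi'+\xi'\xi$ would be a nonzero scalar, since a nondegenerate ternary form has no isotropic plane. This scalar would be annihilated by $\varphi(t)$, which is impossible. Hence $x=x'$.
\end{proof}

\subsection{Counting for a fixed binary form}

\begin{lemma}\label{lem:nu}
If $d\ge1$, then $\nu(\varphi)\ll WY^{38}|f|^{-2d}$.
\end{lemma}

\begin{proof}
Let $A\va$ be the line of $\varphi$. The space $\varphi D=\{\va\vb^t:\vb\in E\}$ has dimension $2d$ over $\Q$. Since $\ell$ is a unit in $A$, we have a linear map
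\[
\Psi:I_{m+1}\otimes\Q\to\varphi D,\qquad\varphi'\mapsto\varphi\bar\varphi'/\ell\bmod f.
\]
We first show that $\Psi$ is surjective. If $\Psi(\varphi')=0$, then $\varphi\bar\varphi'=\ell f\omega$ with $\omega\in\cO_{\gamma+1}\otimes\Q$, and $\omega$ determines $\varphi'$. Taking norms shows that $g\mid\Nr(\omega)$. By Lemma~\ref{lem:clifford}(4), the kernel has dimension at most $2\gamma+3$. The image therefore has dimension at least $(4m+1)-(2\gamma+3)=2d$, as required.

To each vector $\va'$ counted by $\nu(\varphi)$, we attach the functional
\[
\kappa:\varphi D\to\Q,\qquad\kappa(\va\vb^t)=\lc(\vb^t\va')/f_0.
\]
The pairing $\lc(\alpha\beta)$ on $A$ is perfect and $\Psi$ is surjective, so $\kappa\circ\Psi$ determines $\va'$. Whenever $\va'=\beta\va$, we have $\kappa(\psi)=\lc(\Tr(\beta\psi))/f_0$. We use this with two choices of $\beta$.

First take $\beta\in D_\infty$ with $|\beta|\le2$. By \eqref{eq:pairing}, the functional $\kappa\circ\Psi$ has norm $O(\rho)$, where
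\[
\rho=\frac{|\varphi|}{T|f|}.
\]
Next take $\beta\in\fD$. Since $\Tr(\fD)\subseteq R$, it follows from \eqref{eq:lc} that $\kappa$ takes integer values on $\varphi D\cap R_{d-2}\fD$. By \eqref{eq:pairing}, we have $\Psi(I_{m+1})\subseteq R_{2m}\fD$. Hence $\kappa\circ\Psi$ takes integer values on a sublattice of $I_{m+1}$, independent of $\va'$, whose index is at most
\[
[R_{2m}\fD:R_{d-2}\fD]=|f_0|^{4(\gamma+3)}\ll Y^{32}.
\]

By Lemma~\ref{lem:short} and \eqref{eq:fsize}, we have $\rho\lambda_i(I_{m+1})\gg Y^{-1/(2M)}$ for all $i$. As $4m+1\le8M$, Lemma~\ref{lem:dual} gives
\[
\nu(\varphi)\ll Y^{32}\prod_{i=1}^{4m+1}\bigl(1+\rho\lambda_i(I_{m+1})\bigr)\ll Y^{36}\rho^{4m+1}\det I_{m+1}.
\]
By Lemmas~\ref{lem:det} and~\ref{lem:short}, this is
\[
\ll Y^{36}W^{1/2}\mu^{(4m+1)/2}|f|^{-4m-1}\ll WY^{38}|f|^{-2d}.\qedhere
\]
\end{proof}

\subsection{Completing the proof in the relatively minimal case}
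There are $O(1)$ choices for $g$ and $d$. By Lemma~\ref{lem:recover}, only $O(1)$ points have $d=0$. For $d\ge1$ and fixed $f$, we combine Proposition~\ref{prop:lines} with Lemmas~\ref{lem:recover} and~\ref{lem:nu}. This shows that the number of corresponding points is
\[
\ll WY^{38}|f|^{19-d}(\log B)^{O(1)}.
\]
There are $O(S^{d+1})$ forms of degree $d$ with $|f|\asymp S$. Summing over dyadic $S\ll Y$, we obtain
\[
\#\mathcal X\ll WY^{58}(\log B)^{O(1)}=W^{1+58/M}(\log B)^{O(1)}.
\]
Taking $M$ large in terms of $\eps$ proves Theorem~\ref{thm:main} in this case.

\section{The upper bound in the presence of split fibres}\label{sec:split}

We now suppose that $\Delta$ has a split factor. Choose one of least degree $j$, and let $k$ be the field of one of its roots. If $j=1$, then $X$ contains three coplanar rational lines, and Theorem~\ref{thm:main} is Heath-Brown's result \cite{HB97}. We therefore assume $j\ge2$, and we keep the notation $W=B^{4/3}$.

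\subsection{Contracting lines}
Label the five singular fibres $L_i+L_i'$ so that $L_1,\dots,L_j$ form a Galois orbit. We recall the classical description of the $16$ lines disjoint from $L$; see \cite[Chapter IV]{Manin}. Each of them meets exactly one line from every pair $\{L_i,L_i'\}$. This identifies them with the sign vectors in $\{\pm\}^5$ of one fixed parity, and two of them meet exactly when their sign vectors differ in four places.

Let $Z$ be the sum of those among the $16$ lines which meet all of $L_1,\dots,L_j$, and define $Z'$ in the same way using $L_1',\dots,L_j'$. Both divisors are defined over $\Q$. If $j=4$, then $Z$ is a rational line. It singles out a rational line in the fifth fibre, contrary to the minimality of $j$. Thus $j\in\{2,3,5\}$. If $j=5$, we choose the labelling so that $Z\ne0$. In the three cases, $Z$ consists of $4$, $2$ and $1$ pairwise disjoint lines, respectively.

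For a divisor $C$ over $\Q$, let $H_C$ be an associated height. We have $H_L\asymp H/T$, so by Lemma~\ref{lem:conics} we may restrict attention to points with $H_L(x)\ll B^{1/3}$. We claim that it is enough to count $x\in U(\Q)$ with
\begin{equation}\label{eq:splitrange}
H(x)H_L(x)\ll W,\qquad H_Z(x)^{j-1}\ll W.
\end{equation}
For $j\in\{2,3\}$, intersecting with $L$ and all the $L_i,L_i'$ shows that
\[
(j-1)(Z+Z')\sim2(-K_X+L).
\]
So each of our points satisfies \eqref{eq:splitrange} for $Z$ or for $Z'$, and the two cases are symmetric. For $j=5$, we apply Lemma~\ref{lem:conics} to the conic bundle given by the rational line $Z$. This allows us to assume $H_Z(x)\ll B^{1/3}$, which proves the claim.

Contracting $L$ and $Z$ gives a del Pezzo surface $X_0$ of degree $8$, $6$ or $5$, respectively. The image of $L$ is a rational point. The classes $-K_X-L_i$, for $i\le j$, descend to the conic classes of $X_0$. Let $P=\Res_{k/\Q}\PP^1$. There are a subgroup $G\subseteq\PGL_2$ of dimension $j-2$, a $G$-invariant open subset $P^\circ\subseteq P$, and a $G$-torsor
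\[
\pi:P^\circ\to X_0,
\]
described as follows.
\begin{enumerate}
\item If $j=2$, then $X_0$ is a form of $\PP^1\times\PP^1$ with a rational point, so $X_0\simeq P$. We take $G=1$ and $P^\circ=P$.
\item If $j=3$, let $k'$ be the quadratic \'etale algebra given by the two triples of disjoint lines on $X_0$. Let $G$ be the torus $k'^\times/\Q^\times$, taken to be diagonal if it is split. Let $P^\circ$ consist of the triples in which each of the two fixed points of $G$ occurs at most once. Then $P^\circ/G$ is a sextic del Pezzo surface with a rational point, and the Galois action on its lines agrees with that for $X_0$. A sextic del Pezzo surface with a rational point is determined by this action; see \cite{Blunk}.
\item If $j=5$, let $G=\PGL_2$, and let $P^\circ$ consist of the quintuples in which no three points coincide. The quotient is the quintic del Pezzo surface attached to $k$, and hence is $X_0$; see \cite[\S3.1]{Sko}.
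\end{enumerate}

\subsection{Completing the proof of Theorem~\ref{thm:main}}
We regard $U$ as a subset of $X_0$. Every $x\in X_0(\Q)$ lifts to $P^\circ(\Q)$. Indeed, twisting $\PP^1$ by the torsor $\pi^{-1}(x)$ gives a conic with a $k$-point. When $G\ne1$ the degree of $k$ is odd, so this conic has a rational point. The torsor is then trivial, because $H^1(\Q,G)$ injects into the Brauer group of $\Q$.

Write $\mathbb A$ for the adeles of $\Q$. There is a compact subset of $P^\circ(\mathbb A)$ whose image contains $X_0(\Q)$. At almost all primes this follows from Lang's theorem and Hensel's lemma. At each remaining place $w$, the map $\pi$ is open on $\Q_w$-points, and its image is open and closed in the compact space $X_0(\Q_w)$.

By reduction theory, $G(\mathbb A)=G(\Q)\mathcal S\mathcal C$ with $\mathcal C$ compact. Here $\mathcal S=\{1\}$ if $G$ is trivial or anisotropic, and otherwise $\mathcal S$ consists of the real matrices $g_s=\diag(s,s^{-1})$ with $s\in2^\Z$. We may therefore choose a lift $z=(z_1:z_2)\in\PP^1(k)$ of $x$, and $g_s\in\mathcal S$, such that $g_s^{-1}z$ lies in a fixed compact set $\Omega\subset P^\circ(\mathbb A)$. Define
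\[
\mathcal H_s(z)=\frac1{\mathfrak N(z_1,z_2)}\prod_{\sigma:k\to\mathbb C}\max\bigl(s^{-1}|\sigma z_1|,\,s|\sigma z_2|\bigr),
\]
where $\mathfrak N(z_1,z_2)$ is the norm of the fractional ideal generated by $z_1,z_2$. Since $G$ has a bi-invariant volume form, there is a $G$-equivariant isomorphism $\pi^*K_{X_0}\simeq K_{P^\circ}$. Comparing metrics on $\Omega$, and noting that $-K_{X_0}$ pulls back to $-K_X+L+Z$ on $X$, we find that
\begin{equation}\label{eq:liftheight}
\mathcal H_s(z)^2\asymp H(x)H_L(x)H_Z(x)\ll WH_Z(x).
\end{equation}
If $\mathcal S\ne\{1\}$, then $z\in P^\circ$ forces $z_1z_2\ne0$, and hence $\mathcal H_s(z)\ge\max(s,s^{-1})^j$. So only $O(\log B)$ values of $s$ occur, and we fix one of them.

Let $Z_0\subset X_0$ be the finite reduced image of $Z$. Let $d_w\le1$ be the $w$-adic distance from $x$ to $Z_0$, defined at the primes by a fixed integral model. Put $a=\prod_pd_p^{-1}\in\Z$, and let $\delta\le1$ be a power of $2$ comparable to $d_\infty$. Then $H_Z(x)\asymp a/\delta$.

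The variety $\pi^{-1}(Z_0)$ is smooth of dimension $j-2$, and remains so over $\Z_p$ for almost all $p$. For those primes it has $O(p^{e(j-2)})$ points modulo $p^e$. At the remaining places, the points of a fixed compact set lying within $O(d_w)$ of it are covered by $O(d_w^{-(j-2)})$ balls of radius $d_w$. For fixed $a$ and $\delta$, our lifts thus fall into
\begin{equation}\label{eq:cover}
\ll B^\eps(a/\delta)^{j-2}
\end{equation}
classes, in each of which $z$ is fixed modulo $a$ and $g_s^{-1}z$ lies in a ball of radius $\delta$ in $P(\R)$.

Let $z\ne z'$ lie in one class, and suppose that $g_s^{-1}z$ and $g_s^{-1}z'$ are at distance $\delta'$ in $P(\R)$. The nonzero element $z_1z_2'-z_2z_1'$ belongs to the ideal $a(z_1,z_2)(z_1',z_2')$. Taking norms and using \eqref{eq:liftheight}, we get
\[
a^j\ll\delta'^{\,j}\,\mathcal H_s(z)\mathcal H_s(z')\ll\delta'^{\,j}\,Wa/\delta.
\]
Since $P(\R)$ has dimension $j$, each class contains $\ll1+W(\delta/a)^{j-1}$ lifts. Together with \eqref{eq:cover}, this bounds the number of points satisfying \eqref{eq:splitrange} by
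\[
\ll B^{\eps}\log B\sum_{\substack{a,\,\delta\\(a/\delta)^{j-1}\ll W}}\left(\Bigl(\frac a\delta\Bigr)^{j-2}+\frac{W\delta}a\right)\ll WB^{2\eps}.
\]
This completes the proof of Theorem~\ref{thm:main}.\qed

\section{The asymptotic formula for other ample heights}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
We have $H_\alpha(x)\asymp H(x)T(x)^\alpha$. Since $\alpha>1/2$, we can choose $\eta>0$ with $\alpha(\frac12-\eta)>\frac14$. If $H_\alpha(x)\le B$ and $T(x)>B^{1/2-\eta}$, then
\[
H(x)\ll B^{1-\alpha(1/2-\eta)}.
\]
The exponent is less than $3/4$, so Theorem~\ref{thm:main} shows that there are $o(B)$ such points.

Now fix $T_0\ge1$. By Lemma~\ref{lem:conics}, the points with $T_0\le T(x)\le B^{1/2-\eta}$ contribute
\[
\ll\sum_{T\text{ dyadic}}T^\eps\bigl(T^2+BT^{-\alpha}\bigr)\ll B^{1-\eta}+BT_0^{-1/4},
\]
provided that $\eps$ is small enough.

There remain finitely many smooth fibres, on each of which $H_\alpha$ is an anticanonical height. A fibre without rational points contributes nothing. Every other fibre is isomorphic to $\PP^1$ and contributes $(c_t+o(1))B$ with $c_t>0$, by Peyre's form of Schanuel's theorem \cite[Corollaire 6.2.18]{Peyre}. Such fibres exist, since all but finitely many rational points of $L$ lie on smooth fibres. The preceding estimate with $T_0=1$ shows that $c=\sum_tc_t$ converges. Letting first $B\to\infty$ and then $T_0\to\infty$ proves the theorem.
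\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} V.~V. Batyrev and Yu.~I. Manin, Sur le nombre des points rationnels de hauteur born\'ee des vari\'et\'es alg\'ebriques, \emph{Math. Ann.} \textbf{286} (1990), 27--43.

\bibitem{Blunk} M. Blunk, Del Pezzo surfaces of degree $6$ over an arbitrary field, \emph{J. Algebra} \textbf{323} (2010), 42--58.

\bibitem{Broberg} N. Broberg, Rational points on cubic surfaces, in \emph{Rational points on algebraic varieties}, Progr. Math. \textbf{199}, Birkh\"auser, 2001, 13--35.

\bibitem{BSJ} T.~D. Browning and M. Swarbrick Jones, Counting rational points on del Pezzo surfaces with a conic bundle structure, \emph{Acta Arith.} \textbf{163} (2014), 271--298.

\bibitem{Cassels} J.~W.~S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{FL} C. Frei and D. Loughran, Rational points and non-anticanonical height functions, \emph{Proc. Amer. Math. Soc.} \textbf{147} (2019), 3209--3223.

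\bibitem{GH} J. Glas and L. Hochfilzer, Rational points on del Pezzo surfaces of low degree, arXiv:2401.04759.

\bibitem{HB97} D.~R. Heath-Brown, The density of rational points on cubic surfaces, \emph{Acta Arith.} \textbf{79} (1997), 17--30.

\bibitem{HB98} D.~R. Heath-Brown, Counting rational points on cubic surfaces, \emph{Ast\'erisque} \textbf{251} (1998), 13--30.

\bibitem{Kuz} A. Kuznetsov, Derived categories of quadric fibrations and intersections of quadrics, \emph{Adv. Math.} \textbf{218} (2008), 1340--1369.

\bibitem{Laz} R. Lazarsfeld, Brill--Noether--Petri without degenerations, \emph{J. Differential Geom.} \textbf{23} (1986), 299--307.

\bibitem{Manin} Yu.~I. Manin, \emph{Cubic forms}, second edition, North-Holland, 1986.

\bibitem{Peyre} E. Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano, \emph{Duke Math. J.} \textbf{79} (1995), 101--218.

\bibitem{Sal15} P. Salberger, Uniform bounds for rational points on cubic hypersurfaces, in \emph{Arithmetic and geometry}, London Math. Soc. Lecture Note Ser. \textbf{420}, Cambridge Univ. Press, 2015, 401--421.

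\bibitem{Sal23} P. Salberger, Counting rational points on projective varieties, \emph{Proc. London Math. Soc.} \textbf{126} (2023), 1092--1133.

\bibitem{Sko} A.~N. Skorobogatov, \emph{Torsors and rational points}, Cambridge Tracts in Math. \textbf{144}, Cambridge Univ. Press, 2001.

\bibitem{Wood} M.~M. Wood, Rings and ideals parameterized by binary $n$-ic forms, \emph{J. London Math. Soc.} \textbf{83} (2011), 208--231.

\bibitem{Yun} Z. Yun, Orbital integrals and Dedekind zeta functions, in \emph{The legacy of Srinivasa Ramanujan}, Ramanujan Math. Soc. Lect. Notes Ser. \textbf{20}, 2013, 399--420.

\end{thebibliography}

\end{document}
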